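\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\EX}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{An $\Omega(d^{1/12})$ Quantum Lower Bound for Monotonicity Testing\\ of Boolean Functions on $d$-Dimensional Hypergrids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Testing whether a Boolean function $f:[n]^d\to\{0,1\}$ is monotone takes about $\sqrt d$ classical queries. Quantum testers are faster: [Belovs--Blais, 2015] give one with $\widetilde O(d^{1/4}/\sqrt\eps)$ queries on the hypercube. No quantum lower bound growing with $d$ was known, which left open the possibility of an exponential speedup.

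We prove that every quantum monotonicity tester makes $\Omega(d^{1/12}/\sqrt\eps)$ queries, even with adaptivity and two-sided error. The quantum complexity is therefore polynomial in $d$, although we do not determine the exponent. For non-adaptive quantum testers we do determine it. They need $\Omega(\sqrt d/\log d)$ queries, which matches the classical tester of [Black--Chakrabarty--Seshadhri, FOCS 2023] up to a $d^{o(1)}$ factor.
\end{abstract}

\section{Introduction}

Few problems in property testing have been studied as closely as monotonicity of Boolean functions. Goldreich, Goldwasser, Lehman, Ron, and Samorodnitsky~\cite{GGLRS} posed it for the hypercube, and Dodis et al.~\cite{DGLRRS} for hypergrids. This paper concerns its quantum query complexity. (See \S\ref{sec:related} for more background.)

Order $[n]^d$ coordinatewise. A function $f:[n]^d\to\{0,1\}$ is monotone if $x\preceq y$ implies $f(x)\le f(y)$. It is $\eps$-far from monotone if at least an $\eps$ fraction of its values must change to make it monotone. The case $n=2$ is the hypercube, which we write as $\{0,1\}^d$. A \emph{quantum $\eps$-tester} has access to the unitary $|x,b\rangle\mapsto|x,b\oplus f(x)\rangle$. It must accept monotone functions and reject $\eps$-far functions, with error at most $1/3$. It is \emph{non-adaptive} if it applies all its queries in parallel to a single, possibly entangled, state and then measures.

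For classical testers the exponent of $d$ is settled. Khot, Minzer, and Safra~\cite{KMS} use $\widetilde O(\sqrt d/\eps^2)$ queries on the hypercube. Black, Chakrabarty, and Seshadhri~\cite{BCS23} use $d^{1/2+o(1)}/\eps^2$ queries on every hypergrid. Chen, Chen, Cui, Pires, and Stockwell~\cite{CCCPS} show that even adaptive testers cannot lower the exponent $1/2$.

For quantum testers, only upper bounds have been available. Belovs and Blais~\cite{BB15} gave a $\widetilde O(d^{1/4}/\sqrt\eps)$-query tester for the hypercube in 2015. To our knowledge, no lower bound growing with $d$ has been proved, and a recent summary of the state of the art leaves this entry blank~\cite[Table 1]{Naik}. There were reasons to suspect a much faster tester. Exponential quantum speedups do occur in property testing~\cite{BFNR}, and standard hard distributions for classical testers can be told apart from a few quantum examples~\cite{CNS}. Can monotonicity be tested with $\mathrm{polylog}(d)$ quantum queries? We show that it cannot.

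\begin{theorem}\label{thm:adaptive}
There is a constant $\eps_1>0$ such that the following holds for all large $d$, all even $n$, and all $\eps\in[2^{-\sqrt d/2},\eps_1]$. Every quantum $\eps$-tester for monotonicity of $f:[n]^d\to\{0,1\}$ makes $\Omega(d^{1/12}/\sqrt\eps)$ queries.
\end{theorem}

For non-adaptive testers, our method gives a nearly optimal bound.

\begin{theorem}\label{thm:nonadaptive}
For all large $d$, all even $n$, and all $\eps\le\eps_1$, every non-adaptive quantum $\eps$-tester for monotonicity of $f:[n]^d\to\{0,1\}$ makes $\Omega(\sqrt d/\log d)$ queries.
\end{theorem}

Combining these theorems with known testers gives the following picture.

\begin{corollary}\label{cor:summary}
Fix $\eps\le\eps_1$ and let $n$ be even. The quantum query complexity of $\eps$-testing monotonicity on $[n]^d$ lies between $\Omega(d^{1/12})$ and $d^{1/4+o(1)}$. The non-adaptive quantum query complexity is $d^{1/2\pm o(1)}$.
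\end{corollary}

So the quantum advantage for this problem is at most polynomial, and any polynomial advantage requires adaptivity. The proof of Theorem~\ref{thm:adaptive} has two parts.
\begin{itemize}
\item \emph{A unitary coupling.} We keep the description of a random input in superposition. One fixed reflection of this description approximately turns a run on monotone inputs into a run on far inputs.
\item \emph{A bound on what the tester learns.} The coupling fails only to the extent that the tester has learned about individual terms of a random DNF. We bound this knowledge by an exponential moment.
\end{itemize}

\subsection{Description of the Hard Instances}

We work on the hypercube until \S\ref{sec:final}, and we assume throughout that $d$ exceeds a suitable constant. Set
\[
w=\lfloor\sqrt d\rfloor,\qquad M=2^w,\qquad \cM=\bigl\{x\in\{0,1\}^d:\ \bigl||x|-d/2\bigr|\le\sqrt d\bigr\},
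\]
where $|x|$ is the Hamming weight. We call $\cM$ the \emph{middle layers}.

A \emph{table} is an array $T\in[d]^{M\times w}$, and its rows are \emph{terms}. The first entry $T_{a,1}$ of term $a$ is its \emph{head}. The other $w-1$ entries form its \emph{body}. A point \emph{satisfies} a body if it equals $1$ on every coordinate listed there.

\begin{definition}[Hard Instances]
For a table $T$ and $x\in\cM$, let
\[
f_T(x)=\bigvee_{a=1}^M\Bigl(x_{T_{a,1}}\wedge\bigwedge_{j=2}^w x_{T_{a,j}}\Bigr),\qquad
g_T(x)=\bigvee_{a=1}^M\Bigl(\neg x_{T_{a,1}}\wedge\bigwedge_{j=2}^w x_{T_{a,j}}\Bigr).
\]
Both functions are $0$ below the middle layers and $1$ above them.
\end{definition}

From now on, $T$ is uniformly random. Then $f_T$ is a truncated Talagrand DNF~\cite{Tal}, and it is always monotone. The next claim is proved in \S\ref{app:far}.

\begin{claim}\label{clm:far}
There is an absolute constant $\eps_0>0$ such that $g_T$ is $\eps_0$-far from monotone with probability at least $\eps_0$.
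\end{claim}

The \emph{advantage} of an algorithm is the absolute difference between its acceptance probabilities on $f_T$ and on $g_T$, each averaged over $T$.

\begin{theorem}[Main Theorem]\label{thm:main}\leavevmode
\begin{enumerate}
\item Every $q$-query quantum algorithm has advantage $O(q^{3/2}/d^{1/8})$.
\item Every non-adaptive $q$-query quantum algorithm has advantage $O\bigl((q\log d/\sqrt d)^{1/2}\bigr)$.
\end{enumerate}
\end{theorem}

Theorems~\ref{thm:adaptive} and~\ref{thm:nonadaptive} are derived from this in \S\ref{sec:final}.

\subsection{Analysis Overview}

\paragraph{Why the classical arguments do not transfer.}
Classical lower bounds for Talagrand DNFs keep track of the queries that satisfy each term, and show that these queries lie close together. A single quantum query can touch every term at many distant points, and the tester can make these contributions interfere. There is no transcript on which to condition. The adversary method with positive weights does not help either, since it cannot exceed $O(1/\eps)$ for a testing problem~\cite{HLS}.

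\paragraph{Reflecting the head.}
Store each entry of $T$ in its own register, initially in the uniform state $u\in\mathbb C^d$. For a query $x$, let $e_1$ and $e_0$ be the uniform states on the coordinates where $x$ is $1$ and $0$, respectively. A satisfied term leaves its head in state $e_1$ under $f_T$, and in state $e_0$ under $g_T$.

Since $x$ is nearly balanced, $u\approx(e_0+e_1)/\sqrt2$. Hence the reflection about $u$ nearly swaps $e_0$ and $e_1$, and it does so \emph{for all $x\in\cM$ at once}. No permutation of the coordinates has this property. The tester cannot see an operation on the table, so it suffices to show that reflecting all heads converts one run into the other.

\paragraph{Hiding the head in the body.}
The conversion fails when a head is orthogonal to both $e_0$ and $e_1$. We call such a register \emph{stray}. In the run on $f_T$, the head plays the same role as the other entries of its term. So if a satisfied term has $\beta$ stray registers, its head is stray with probability only $\beta/w$.

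An adaptive tester can satisfy many terms at once, and a union bound over them would lose a polynomial factor. But the reflection undoes an answer of $1$ only if \emph{every} satisfied term has a stray head. It is therefore enough to examine the first one.

\paragraph{Counting stray registers.}
Whether a register is stray depends on the current query, so we track a proxy that does not. Let $N$ be the number of registers of a term that are orthogonal to $u$. The state $e_1$ contributes to $N$ with probability about $1/2$, while a stray register always contributes. Thus a satisfied term has $N\approx w/2+\beta/2$.

A query moves $N$ from $0$ to about $w/2$ with amplitude $O(2^{-w/2})$. Apart from this, we show that it changes $N$ by only about $\sqrt w$. After $t$ queries we get $\beta=O((t+1)\sqrt w)$ on average, so the next query adds error $O(\sqrt{t+1}\,w^{-1/4})$. These errors sum to $O(q^{3/2}w^{-1/4})$.

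\paragraph{Road map.}
Section~\ref{sec:prelim} sets up the model. Section~\ref{sec:defs} defines the reflection and states two key lemmas. Section~\ref{sec:analysis} proves the first lemma and deduces the adaptive bound, and \S\ref{sec:growth} proves the second lemma. Section~\ref{sec:parallel} treats non-adaptive algorithms. Section~\ref{sec:final} handles small $\eps$ and hypergrids.

\subsection{Related Work}\label{sec:related}

The edge tester of~\cite{GGLRS} makes $O(d/\eps)$ queries. Chakrabarty and Seshadhri~\cite{CS} gave the first tester sublinear in $d$. It was improved in~\cite{CST,KMS}, and analogous testers for hypergrids were given in~\cite{BCS20,BCS23}.

Non-adaptive classical lower bounds were developed in~\cite{FLNRRS,CST,CDST,CWX}, reaching $\widetilde\Omega(\sqrt d)$. Belovs and Blais~\cite{BB16} proved the first polynomial adaptive bound, $\widetilde\Omega(d^{1/4})$. It was raised to $\widetilde\Omega(d^{1/3})$ in~\cite{CWX} and to $\Omega(d^{1/2-c})$ in~\cite{CCCPS}, for every $c>0$ and a suitable constant $\eps$.

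Our instances are close to those of~\cite{BB16}, who negate one global set of variables in a Talagrand DNF. We choose the negated variable separately for each term, in the spirit of the independent anti-dictators of~\cite{CWX}.

Quantum property testing is surveyed in~\cite{MdW}. The closest earlier lower bound is due to Naik~\cite{Naik}. She considers testers that only receive copies of $2^{-d/2}\sum_x|x,f(x)\rangle$, a model studied for monotonicity in~\cite{CNS}, and shows that $\Theta(d)$ copies are needed for constant $\eps$. That model is weaker than even non-adaptive queries, and the bound does not extend to queries.

We draw on several standard ideas: the hybrid argument~\cite{BBBV}, keeping the input in superposition~\cite{Amb}, counting non-uniform registers~\cite{Zha}, and exponential progress measures~\cite{Spa}. Our reflection can be viewed as an adversary matrix with negative entries~\cite{HLS}. The new steps are the use of this reflection to negate a literal, and the control of its error through the symmetry between head and body.

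\subsection{Discussion}

The gap between $d^{1/12}$ and $d^{1/4}$ remains open. Our loss comes from the $\sqrt w$ fluctuation in $N$, which lets $\beta$ grow by $\sqrt w$ per query in our analysis. We suspect, but have not proved, that a quantum algorithm can exploit this fluctuation and distinguish $f_T$ from $g_T$ with about $d^{1/12}$ queries. If so, a better lower bound needs different instances. It is also possible that the tester of~\cite{BB15} can be improved.

\section{Technical Preliminaries}\label{sec:prelim}

\subsection{The Middle Layers}

For $x\in\cM$ we write $p=|x|/d$. The following fact is immediate from $|1-2p|\le2/\sqrt d\le 2/w$.

\begin{fact}\label{fact:middle}
Let $x\in\cM$ and $k\le w$. A product of $k$ factors, each equal to $p$ or $1-p$, lies between $2^{-k}/8$ and $e^2 2^{-k}$.
\end{fact}

\subsection{Keeping the Table in Superposition}

We use the phase oracle $|x,b\rangle\mapsto(-1)^{bf(x)}|x,b\rangle$, which is the standard oracle conjugated by a Hadamard gate on $b$. A $q$-query algorithm alternates unitaries $U_0,\dots,U_q$ with $q$ queries. It then makes a two-outcome projective measurement.

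We add a \emph{register} $\mathbb C^d$ for each entry of the table. Every register starts in the state $u=d^{-1/2}\sum_i|i\rangle$, and the unitaries $U_t$ do not act on these registers. Let $O$ and $O'$ be the unitaries that query $f_T$ and $g_T$, respectively, controlled on the table being $T$. Running the algorithm with $O$ or $O'$ gives exactly the corresponding acceptance probability averaged over $T$.

Let $\psi_t$ and $\psi'_t$ be the joint states just after $U_t$ in the two runs. A vector is \emph{symmetric} if it is invariant under permuting the $w$ registers of any one term. Such permutations commute with $O$ and fix the initial state, so every $\psi_t$ is symmetric.

A query $(x,b)$ is \emph{live} if $b=1$ and $x\in\cM$. On all other queries, $O$ and $O'$ apply the same sign and leave the table alone. Define
\[
Q_x=\sum_{i:x_i=1}|i\rangle\langle i|,\qquad \Pi_x=Q_x^{\otimes w},\qquad \Pi'_x=(I-Q_x)\otimes Q_x^{\otimes(w-1)} .
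\]
On a live query $x$, the oracles act on the table as $O=2P_x-I$ and $O'=2P'_x-I$, where
\[
P_x=(I-\Pi_x)^{\otimes M},\qquad P'_x=(I-\Pi'_x)^{\otimes M}.
\]
When an operator indexed by $x$ is applied to a joint state, it is controlled on the query and is zero on queries that are not live. Its norm is then the maximum of its norms over $x\in\cM$.

\section{The Reflection and Stray Registers}\label{sec:defs}

\begin{definition}[Reflection]
Let $R=2uu^*-I$. Let $V$ apply $R$ to the head register of every term.
\end{definition}

The operator $V$ is unitary and satisfies $V^2=I$. It fixes the initial state, and it commutes with every $U_t$ and with the final measurement.

\begin{claim}\label{clm:hybrid}
The advantage is at most $2\norm{\psi'_q-V\psi_q}$, and
$\norm{\psi'_q-V\psi_q}\le\sum_{t<q}\norm{(VO'V-O)\psi_t}$.
\end{claim}

\begin{proof}
The states $V\psi_q$ and $\psi_q$ have the same acceptance probability, which gives the first bound. For the second, $\psi'_0=V\psi_0$ and
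\[
\psi'_{t+1}-V\psi_{t+1}=U_{t+1}\bigl(O'(\psi'_t-V\psi_t)+V(VO'V-O)\psi_t\bigr).\qedhere
\]
\end{proof}

\begin{definition}[Flat and Stray Registers]
For $x\in\cM$, let $e_1$ and $e_0$ be the uniform unit vectors supported on $\{i:x_i=1\}$ and $\{i:x_i=0\}$. Let $K_x=\mathrm{span}(e_0,e_1)$. A register is \emph{flat} if it lies in $K_x$ and \emph{stray} if it lies in $K_x^\perp$. It is \emph{true} if it lies in the range of $Q_x$ and \emph{false} if it lies in the kernel.
\end{definition}

We have $u=\sqrt p\,e_1+\sqrt{1-p}\,e_0\in K_x$. Both $Q_x$ and $R$ preserve $K_x$ and $K_x^\perp$, and $R=-I$ on $K_x^\perp$. In particular, the measurements ``true or false'' and ``flat or stray'' commute. The following experiment is used only in the analysis.

\begin{definition}[Inspection]
To \emph{inspect} a joint state, measure the query. If it is not live, set $\beta=\xi=\gamma=0$. Otherwise, measure whether each register is true or false, and whether it is flat or stray. Then define:
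\begin{itemize}
\item $\beta$, the number of stray registers in the first term whose registers are all true, or $0$ if there is no such term;
\item $\xi$, the number of terms that have a stray register;
\item $\gamma$, the number of terms whose body registers are all true.
\end{itemize}
\end{definition}

The first lemma bounds the error of one query by these quantities. It is proved in \S\ref{sec:onequery}.

\begin{lemma}[Error of One Query]\label{lem:error}
For every symmetric unit vector $\psi$, inspecting $\psi$ gives
\[
\norm{(VO'V-O)\psi}\le 2\sqrt{\frac{\EX\beta+\EX\xi}{w}}+4\sqrt{\frac{\EX\gamma}{d}} .
\]
\end{lemma}

The second lemma says that the quantities grow slowly. It is proved in \S\ref{sec:growth}.

\begin{lemma}[Growth Lemma]\label{lem:growth}
Inspecting $\psi_t$ gives $\EX\beta\le4(t+1)\sqrt w$ and $\EX\xi,\ \EX\gamma\le36(t+1)^2$.
\end{lemma}

\section{Tester Analysis}\label{sec:analysis}

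\subsection{Proof of Lemma~\ref{lem:error}}\label{sec:onequery}

The operator $VO'V-O$ vanishes on queries that are not live. On a live query $x$ it equals $2(VP'_xV-P_x)$. Let $G_{x,a}$ project onto the states in which all body registers of term $a$ are true. For a projector $H$ on one register, write
\[
P_x[H]=\prod_{a=1}^M\bigl(I-H_aG_{x,a}\bigr),
\]
where $H_a$ applies $H$ to the head of term $a$. Then $P_x=P_x[Q_x]$ and $VP'_xV=P_x[I-RQ_xR]$.

We compare these through an intermediate projector. Let $H_x$ equal $Q_x$ on $K_x$ and $I-Q_x$ on $K_x^\perp$. It projects onto the registers that are flat and true, or stray and false. Set $P^\circ_x=P_x[H_x]$.

\begin{claim}\label{clm:angle}
$\norm{(VP'_xV-P^\circ_x)\psi}^2\le 4\,\EX\gamma/d$.
\end{claim}

\begin{proof}
Fix a live query. Both operators commute with every $G_{x,a}$ and with the flat-or-stray measurement of every head. Consider a joint eigenspace of these measurements in which $\gamma$ bodies are true and $k\le\gamma$ of their heads are flat.

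On this eigenspace, both operators act as the identity on the terms whose body is not true. On each stray head with a true body, both act as $Q_x$. On the remaining $k$ flat heads, $P^\circ_x$ projects onto $e_0^{\otimes k}$ and $VP'_xV$ projects onto $(Re_1)^{\otimes k}$. Now
\[
\langle e_0,Re_1\rangle^2=4p(1-p)=1-(1-2p)^2\ge1-4/d .
\]
Projectors onto unit vectors with inner product $c$ differ by $\sqrt{1-c^2}$ in norm. So the squared norm of the difference on this eigenspace is at most $1-(1-4/d)^k\le4\gamma/d$. Summing over the orthogonal eigenspaces and over queries proves the claim.
\end{proof}

\begin{claim}\label{clm:stray}
$\norm{(P^\circ_x-P_x)\psi}^2\le(\EX\beta+\EX\xi)/w$.
\end{claim}

\begin{proof}
The outcome of the inspection determines the values of both $P_x$ and $P^\circ_x$. Hence the left side is the probability that the query is live and these values differ.

We have $P_x=1$ exactly when no term is all true. We have $P^\circ_x=1$ exactly when no term has a true body together with a head that is flat and true, or stray and false. Since $\psi$ is symmetric, the distribution of the outcomes is invariant under permuting the registers of any term. There are two ways for the values to differ.

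\emph{Case 1: $P_x=1$ and $P^\circ_x=0$.} Some term has a true body and a head that is stray and false. Fix a term, and for $j\in[w]$ consider the event that its $j$th register is stray and false while all its other registers are true. These $w$ events are disjoint and equally likely, and each implies that the term has a stray register. Summing over terms, this case has probability at most $\EX\xi/w$.

\emph{Case 2: $P_x=0$ and $P^\circ_x=1$.} Some term is all true, and every all-true term has a stray head. In particular, the first all-true term has a stray head. Permuting the registers within a term does not change which term this is. So, conditioned on its index and on $\beta$, its head is stray with probability $\beta/w$. This case has probability at most $\EX\beta/w$.
\end{proof}

Lemma~\ref{lem:error} follows from the two claims and the triangle inequality. \qed

\subsection{Tying it Together: Proof of Theorem~\ref{thm:main}, Part 1}

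We may assume $q\le\sqrt w$, since the bound is trivial otherwise. For $t<q$, Lemmas~\ref{lem:error} and~\ref{lem:growth} give
\[
\norm{(VO'V-O)\psi_t}\le2\sqrt{\frac{4q}{\sqrt w}+\frac{36q^2}{w}}+\frac{24q}{\sqrt d}\le\frac{19\sqrt q}{w^{1/4}} .
\]
The last step uses $q\le\sqrt w$ and $\sqrt d\ge w\ge16$. By Claim~\ref{clm:hybrid}, the advantage is at most $38\,q^{3/2}/w^{1/4}=O(q^{3/2}/d^{1/8})$. \qed

\section{Proof of the Growth Lemma, Lemma~\ref{lem:growth}}\label{sec:growth}

Set $\lambda=1/\sqrt w$ and $\nu=I-uu^*$. On the $w$ registers of one term, define
\[
X=I-(uu^*)^{\otimes w},\qquad D=\Delta^{\otimes w},\qquad\text{where }\Delta=e^{\lambda(\nu-1/2)} .
\]
The projector $X$ detects that the term has left its initial state. The operator $D$ equals $e^{\lambda(N-w/2)}$, where $N$ counts the registers orthogonal to $u$. These two operators commute, and neither depends on the query.

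For $x\in\cM$, let $B_x$ project onto $K_x^\perp$, and define
\[
A_x=\bigl(e_1e_1^*+e^{\lambda/2}Q_xB_x\bigr)^{\otimes w}.
\]
Thus $A_x$ annihilates a term unless it is all true, and it multiplies an all-true term with $k$ stray registers by $e^{\lambda k/2}$.

\begin{claim}\label{clm:single}
For every $x\in\cM$, the following hold.
\begin{enumerate}
\item[(a)] $\norm{\Pi_x(I-X)}=\norm{A_x(I-X)}\le e\,2^{-w/2}$.
\item[(b)] $\norm{D\Pi_xD^{-1}}\le e$.
\item[(c)] $\norm{D\Pi_x(I-X)}\le e^{3/2}\,2^{-w/2}$.
\item[(d)] $\norm{A_xD^{-1}}\le e^{1/2}$.
\end{enumerate}
\end{claim}

\begin{proof}
All four operators are tensor powers, so it suffices to consider one register. The operator $\Delta$ preserves $K_x$ and equals $e^{\lambda/2}I$ on $K_x^\perp$. Since $\langle u,e_1\rangle^2=p$,
\[
\norm{\Delta^{\pm1}e_1}^2=pe^{\mp\lambda}+(1-p)e^{\pm\lambda}\le\cosh\lambda+|1-2p|\sinh\lambda\le\mu,
\]
where $\mu=\exp(\lambda^2/2+2\lambda/w)$. Note that $\mu\ge1$ and $\mu^w=\exp(1/2+2\lambda)\le e$.

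(a) Both $\Pi_x$ and $A_x$ map $u^{\otimes w}$ to $p^{w/2}e_1^{\otimes w}$. Apply Fact~\ref{fact:middle}.

(b) On $K_x$, the operator $\Delta Q_x\Delta^{-1}$ equals $(\Delta e_1)(\Delta^{-1}e_1)^*$, which has norm at most $\mu$. On $K_x^\perp$ it equals $Q_x$. So the tensor power has norm at most $\mu^w\le e$.

(c) We have $\norm{\Delta Q_xu}^2\le p\mu$, and $(p\mu)^w\le e^3\,2^{-w}$.

(d) On $K_x$, the one-register factor is $e_1(\Delta^{-1}e_1)^*$, which has norm at most $\sqrt\mu$. On $K_x^\perp$ it is $Q_x$. So the tensor power has norm at most $\mu^{w/2}\le e^{1/2}$.
\end{proof}

A subscript $a$ now indicates that an operator acts on term $a$.

\begin{claim}\label{clm:recur}
For every term $a$ and every $t$,
\[
\norm{X_a\psi_t}\le6t\cdot2^{-w/2}\qquad\text{and}\qquad\norm{D_aX_a\psi_t}\le2\cdot7^t\cdot2^{-w/2}.
\]
\end{claim}

\begin{proof}
Both norms are $0$ at $t=0$, and the unitaries $U_t$ do not change them. On a live query, let $Y=\prod_{a'\ne a}(I-\Pi_{x,a'})$, so that $O=(2Y-I)-2Y\Pi_{x,a}$. Including the queries that are not live, we can write
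\[
O=S-2Y\Pi_{x,a},
\]
where $S$ is unitary and $Y$ is a projector. Neither $S$ nor $Y$ acts on term $a$, so both commute with $X_a$ and $D_a$.

Let $\psi$ be a unit vector. Since $X_aS(I-X_a)=0$, Claim~\ref{clm:single}(a) gives
\[
\norm{X_aO\psi}\le\norm{X_aOX_a\psi}+2\norm{\Pi_{x,a}(I-X_a)\psi}\le\norm{X_a\psi}+2e\,2^{-w/2}.
\]
This proves the first bound. For the second, split $\psi=X_a\psi+(I-X_a)\psi$ and use parts (b) and (c):
\begin{align*}
\norm{D_aX_aO\psi}&\le\norm{D_aX_a\psi}+2\norm{D_a\Pi_{x,a}\psi}\\
&\le\norm{D_aX_a\psi}+2\norm{D_a\Pi_{x,a}D_a^{-1}}\,\norm{D_aX_a\psi}+2\norm{D_a\Pi_{x,a}(I-X_a)}\\
&\le7\norm{D_aX_a\psi}+9\cdot2^{-w/2}.
\end{align*}
Iterating yields $\norm{D_aX_a\psi_t}\le\frac32(7^t-1)2^{-w/2}$.
\end{proof}

We now prove the three bounds of Lemma~\ref{lem:growth}. In each case, summing over the $M=2^w$ terms cancels a factor $2^{-w}$.

\emph{The bound on $\xi$.} The state $u$ is flat for every query. So the projector onto ``term $a$ has a stray register'' is dominated by $X_a$. Hence
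\[
\EX\xi\le\sum_a\norm{X_a\psi_t}^2\le36t^2 .
\]

\emph{The bound on $\gamma$.} We have $\norm{G_{x,a}(I-X_a)}=p^{(w-1)/2}\le\sqrt2\,e\,2^{-w/2}$ for each $x\in\cM$. Hence
\[
\EX\gamma=\sum_a\norm{G_{x,a}\psi_t}^2\le(6t+\sqrt2\,e)^2\le36(t+1)^2 .
\]

\emph{The bound on $\beta$.} By parts (d) and (a) of Claim~\ref{clm:single}, and by Claim~\ref{clm:recur},
\[
\norm{A_{x,a}\psi_t}\le e^{1/2}\norm{D_aX_a\psi_t}+e\,2^{-w/2}\le7^{t+1}\,2^{-w/2}.
\]
Let $\beta_a$ be the number of stray registers of term $a$ in the inspection. By the definition of $A_x$,
\[
\norm{A_{x,a}\psi_t}^2=\EX\bigl[e^{\lambda\beta_a}\cdot\mathbf 1(\text{the query is live and term $a$ is all true})\bigr].
\]
Either $\beta=0$, or $\beta=\beta_a$ for some all-true term $a$. Therefore $\EX e^{\lambda\beta}\le1+49^{t+1}\le50^{t+1}$. By Jensen's inequality, $\EX\beta\le(t+1)\sqrt w\,\ln50\le4(t+1)\sqrt w$. \qed

\section{Non-Adaptive Algorithms: Proof of Theorem~\ref{thm:main}, Part 2}\label{sec:parallel}

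We may assume $q\le\sqrt d$. Identify vectors in the table registers with functions of $T$, under the $L^2$ norm of the uniform distribution. The initial state is the constant function $1$. Applying $R$ to head $a$ maps a function $h$ to $R_ah=2\EX_ah-h$, where $\EX_a$ averages over $T_{a,1}$.

A non-adaptive algorithm makes a superposition of $q$-tuples of queries. Fix one tuple. We discard its queries that are not live, because they contribute the same sign in both runs. Let $x^1,x^2,\ldots\in\cM$ be the remaining points. In the two runs, the table ends in the states
\[
\phi(T)=\prod_j(-1)^{f_T(x^j)}\qquad\text{and}\qquad\phi'(T)=\prod_j(-1)^{g_T(x^j)} .
\]
Different tuples occupy orthogonal subspaces. So, as in Claim~\ref{clm:hybrid}, the advantage is at most twice the maximum of $\norm{\phi'-V\phi}$ over all tuples.

The plan is to evaluate each head at only one query. Let $J_a$ be the set of indices $j$ such that $x^j$ satisfies the body of term $a$. If $J_a\neq\emptyset$, let $r(a)=\min J_a$, and let $y_a$ be the value of $x^{r(a)}$ on coordinate $T_{a,1}$. Define
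\[
F(y)=\prod_j(-1)^{\bigvee_{a:\,j\in J_a}y_a},\qquad\phi_0=F(y),\qquad\phi'_0=F(\mathbf 1-y).
\]
The sets $J_a$ and the function $F$ depend only on the bodies.

\begin{claim}\label{clm:close}
Both $\norm{\phi-\phi_0}^2$ and $\norm{\phi'-\phi'_0}^2$ are $O(q\log d/\sqrt d)$.
\end{claim}

\begin{proof}
We have $\phi=\phi_0$ and $\phi'=\phi'_0$ unless, for some $a$ and some $j\in J_a$, the points $x^j$ and $x^{r(a)}$ differ on coordinate $T_{a,1}$. Heads are uniform and independent of the bodies. So this event has probability at most
\begin{equation}\label{eq:spread}
\frac1d\sum_{a,j}\EX\bigl[\mathbf 1(j\in J_a)\cdot\norm{x^j-x^{r(a)}}_1\bigr].
\end{equation}
Let $L=3\sqrt d\ln d$. Two points of $\cM$ at distance more than $L$ have at most $d/2+\sqrt d-L/2$ ones in common. They both satisfy a given body with probability at most
\[
2^{1-w}\bigl(1+2/\sqrt d-L/d\bigr)^{w-1}\le2^{1-w}e^2d^{-2}.
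\]
Also $\Pr[j\in J_a]\le2^{1-w}e^2$, by Fact~\ref{fact:middle}. Split each expectation in \eqref{eq:spread} according to whether the distance exceeds $L$, and take a union bound over the $q$ possible values of $r(a)$. Each expectation is then at most $2^{1-w}e^2(L+q/d)$. So \eqref{eq:spread} is $O(qL/d)$, and each squared norm is at most four times this probability.
\end{proof}

\begin{claim}\label{clm:flip}
$\norm{\phi'_0-V\phi_0}=O(q/\sqrt d)$.
\end{claim}

\begin{proof}
Fix the bodies, and let $\kappa$ be the number of terms with $J_a\ne\emptyset$. The reflections on the other heads fix $\phi_0$, since it does not depend on them.

Suppose $J_a\neq\emptyset$. Then $y_a=1$ with probability $p=|x^{r(a)}|/d$. Let $h$ be any $\pm1$-valued function of $y$, and let $h^{(a)}$ be $h$ with the input $y_a$ negated. A direct calculation gives
\[
R_ah-h^{(a)}=(2p-1)\bigl(h|_{y_a=1}-h|_{y_a=0}\bigr),
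\]
which is at most $4/\sqrt d$ in absolute value. Replace the $\kappa$ reflections by negations one at a time. The reflections not yet applied are unitary, so the total error, in $L^2$ over the heads, is at most $4\kappa/\sqrt d$.

Finally, $\kappa$ is a sum of independent indicators with mean at most $2e^2q$. Hence $\EX\kappa^2=O(q^2)$, and averaging over the bodies proves the claim.
\end{proof}

Since $V$ is unitary, Claims~\ref{clm:close} and~\ref{clm:flip} give $\norm{\phi'-V\phi}=O\bigl((q\log d/\sqrt d)^{1/2}\bigr)$. \qed

\section{Proofs of Theorems~\ref{thm:adaptive} and~\ref{thm:nonadaptive}}\label{sec:final}

\paragraph{Constant $\eps$ on the hypercube.}
Take a $q$-query $\eps_0$-tester. Repeat it $O(1)$ times in parallel to reduce its error to $\eps_0/4$. It then rejects $f_T$ with probability at most $\eps_0/4$. By Claim~\ref{clm:far}, it rejects $g_T$ with probability at least $3\eps_0/4$. So its advantage is at least $\eps_0/2$. Theorem~\ref{thm:main} gives $q=\Omega(d^{1/12})$ in general, and $q=\Omega(\sqrt d/\log d)$ if the tester is non-adaptive. The same bounds hold for every $\eps\le\eps_0$.

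\paragraph{Small $\eps$.}
We hide one far instance among $\Theta(1/\eps)$ monotone ones. Write $\mathsf Q$ for bounded-error quantum query complexity. The general adversary bound characterizes $\mathsf Q$ up to constant factors~\cite{LMRSS}, and it is supermultiplicative under composition~\cite{HLS}, including for partial functions~\cite{Kim}. This gives the following standard fact.

\begin{theorem}[\cite{HLS,LMRSS,Kim}]\label{thm:compose}
For every non-constant partial Boolean function $\mathsf P$ and every $k\geq 1$, the OR of $k$ independent instances of $\mathsf P$ has quantum query complexity $\Omega(\sqrt k\cdot\mathsf Q(\mathsf P))$.
\end{theorem}

We also need many incomparable regions of a hypercube. For sets $S_1,\dots,S_{2^s}\subseteq[m]$, let the \emph{cell} $C_a$ consist of the points of $\{0,1\}^m$ that are all ones on $S_a$ and on no other set of the list. The next claim is proved in \S\ref{app:cells}.

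\begin{claim}\label{clm:cells}
There is a constant $c_1\in(0,1)$ such that the following holds for large $m$ and $1\le s\le\sqrt m$. For some choice of the sets, at least $c_12^s$ cells have measure at least $c_12^{-s}$.
\end{claim}

Set $\eps_1=c_1\eps_0/2$ and $m=\lfloor d/2\rfloor$. Given $\eps\in[2^{-\sqrt d/2},\eps_1]$, let $s$ be the largest integer with $c_1\eps_02^{-s}\ge\eps$. Then $1\le s\le\sqrt m$. Claim~\ref{clm:cells} provides $k=\Omega(1/\eps)$ large cells, which we label $C_1,\dots,C_k$. Given $h_1,\dots,h_k:\{0,1\}^{d-m}\to\{0,1\}$, define
\[
h(z,x)=\begin{cases}1&\text{if $z$ is all ones on at least two of the sets},\\ h_a(x)&\text{if $z\in C_a$ with $a\le k$},\\ 0&\text{otherwise.}\end{cases}
\]
Moving $z$ upward from $C_a$ either stays in $C_a$ or enters the first case, and the first case is closed upward. So $h$ is monotone if all the $h_a$ are. If some $h_a$ is $\eps_0$-far, then $h(z,\cdot)$ is $\eps_0$-far for every $z\in C_a$, and so $h$ is $\eps$-far.

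One query to $h$ costs $O(1)$ queries to $(h_1,\dots,h_k)$. Hence an $\eps$-tester computes the OR of $k$ instances of $\eps_0$-testing in dimension $d-m$. By Theorem~\ref{thm:compose}, it makes $\Omega(d^{1/12}/\sqrt\eps)$ queries.

\paragraph{Hypergrids.}
For even $n$, define $\pi:[n]^d\to\{0,1\}^d$ by $\pi(x)_i=\mathbf 1(x_i>n/2)$. If $f$ is monotone, then so is $f\circ\pi$. The grid is a disjoint union of the hypercubes $\prod_i\{j_i,j_i+n/2\}$ for $j\in[n/2]^d$, and on each of them $f\circ\pi$ is a copy of $f$. So if $f$ is $\eps$-far, then so is $f\circ\pi$. A query to $f\circ\pi$ costs one query to $f$, and the simulation preserves non-adaptivity. This proves Theorems~\ref{thm:adaptive} and~\ref{thm:nonadaptive}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:summary}]
Only the upper bounds remain. By~\cite[Theorem 1.3]{BCS20}, restricting an $\eps$-far function to a random subgrid of side $\mathrm{poly}(d/\eps)$ leaves expected distance at least $\eps/2$. The Main Theorem of~\cite{BCS23} gives a one-sided, non-adaptive, $O(1)$-query test on such grids. It rejects functions at constant distance with probability at least $d^{-1/2-o(1)}$. Repeating the combined test gives the non-adaptive bound. Amplitude amplification~\cite{BHMT} gives the bound $d^{1/4+o(1)}$.
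\end{proof}

\appendix
\section{Deferred Proofs}

\subsection{Proof of Claim~\ref{clm:far}}\label{app:far}

Let $x$ satisfy $\bigl||x|-d/2\bigr|\le\sqrt d-1$. By Chebyshev's inequality, at least half of all points do. For a term $a$, let $y$ be $x$ with coordinate $T_{a,1}$ set to $1$. Call the pair $(x,a)$ \emph{good} if $x_{T_{a,1}}=0$, the point $x$ satisfies the body of $a$, and $y$ satisfies no other body.

For a good pair, $x\prec y$ are both in $\cM$, with $g_T(x)=1$ and $g_T(y)=0$. Each endpoint of this edge satisfies exactly one body, namely that of $a$. So either endpoint determines $a$, and hence the edge. The edges of good pairs thus form a matching of violations. Every monotone function differs from $g_T$ on an endpoint of each of them.

By Fact~\ref{fact:middle} and the independence of the terms, $(x,a)$ is good with probability at least
\[
\frac{2^{-w}}8\bigl(1-2e^22^{-w}\bigr)^M\ge\frac{e^{-15}}8\,2^{-w}.
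\]
Summing over $x$ and $a$, the expected distance of $g_T$ from monotone is at least $c=e^{-15}/16$. The distance is at most $1$, so it is at least $c/2$ with probability at least $c/2$. Take $\eps_0=c/2$. \qed

\subsection{Proof of Claim~\ref{clm:cells}}\label{app:cells}

Choose the sets as independent uniform $s$-subsets of $[m]$. At least half of all points $z$ satisfy $\bigl||z|-m/2\bigr|\le\sqrt m$. Such a point is all ones on $S_a$ with probability $\rho=\prod_{i<s}\frac{|z|-i}{m-i}$. For large $m$,
\[
e^{-5}2^{-s}\le2^{-s}(1-4/\sqrt m)^s\le\rho\le\min(e^22^{-s},\,0.6).
\]
So $z$ lies in some cell with probability at least $2^s\rho(1-\rho)^{2^s}\ge e^{-5}\exp(-2^{s+1}\rho)\ge e^{-20}$.

Set $c_1=e^{-20}/4$, and fix sets for which the cells have total measure at least $2c_1$. Cells of measure below $c_12^{-s}$ contribute less than $c_1$ in total. Every cell has measure at most $2^{-s}$, so at least $c_12^s$ cells have measure at least $c_12^{-s}$. \qed

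\end{document}
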